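\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Rel}{\operatorname{Rel}}

\begin{document}

\title{Distribution of spherical configurations over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the finite field form of Graham's problem, which asks whether a dense subset of $\F_q^d$ contains a congruent copy of every configuration of $m$ points on a sphere. First, we give a positive answer in every dimension $d\ge3$ when $q$ is a large prime, or a bounded power of a large prime. No extra dimensions are needed, and the bounds are uniform in the configuration. This follows from a counting theorem: the number of copies of a spherical configuration is asymptotically unchanged when the configuration is dilated. Next, we deduce a version for dense subsets of spheres. Lastly, we show that the answer is negative in every fixed odd characteristic and every fixed dimension, already for twelve points on a circle.
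\end{abstract}

\maketitle

\section{Introduction}

A finite subset $X$ of a Euclidean space is called Ramsey if every colouring of $\R^d$ with a given number of colours contains a monochromatic congruent copy of $X$, once $d$ is large enough. Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EG} proved that a Ramsey set must lie on a sphere, and Graham \cite{Gr} conjectured the converse. For simplices, Bourgain \cite{Bo} proved a density theorem by comparing the numbers of copies at different scales.

We consider the density question over finite fields. Throughout, $q=p^n$ with $p$ an odd prime, and $V$ is a $d$-dimensional space over $\F_q$ with a non-degenerate symmetric bilinear form $x\cdot y$. We put $Q(x)=x\cdot x$. A \emph{configuration} is a tuple $X=(v_1,\dots,v_m)$ of distinct points of $V$. It is \emph{spherical} if, for some $z\in V$, the value $Q(v_i-z)$ does not depend on $i$. Its \emph{congruent copies} are the tuples $(x+Rv_1,\dots,x+Rv_m)$ with $x\in V$ and $R\in O(V)$.

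\begin{problem}[Graham's problem over finite fields]\label{prob}
Fix $m$. For which $d$, if any, does the following hold? For every $\delta>0$ and all sufficiently large $q$, each set $E\subseteq V$ with $|E|\ge\delta q^d$ contains a congruent copy of every spherical configuration of $m$ points.
\end{problem}

For two points this is a question on distances, and Iosevich and Rudnev \cite{IR} showed that every non-zero distance occurs for all $d\ge2$. Simplices were treated by Hart and Iosevich \cite{HI}, and we refer to \cite{PSX} for recent thresholds for distances and triangles. The problem becomes harder when the points are affinely dependent. Lyall, Magyar and Parshall \cite{LMP} solved it, for all large odd $q$, for $k+2$ points spanning $k$ dimensions when $d\ge2k+6$. The closest earlier work is a series of four papers by Sun \cite{Su}, who treated general non-degenerate spherical configurations over prime fields. In Sun's theorem $d$ has to be large in terms of the configuration. As we recall the statement, the constants also depend on the size of the coefficients in the affine relations among the points.

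A related argument appears in the paper of Cheong, Koh, Pham and Vinh \cite{CKPV} on determinants of sums of $2\times2$ matrices. They use the fact that the quadratic function $\det(x+y)$ becomes affine in $y$ when $y$ is confined to a level set of the determinant. In their energy estimate this produces a condition that is invariant under dilations, so the count can be moved to a cone, where it is easier. Our proof has two loosely analogous steps, with polynomials of every degree in place of the determinant.

\subsection{Statement of main results}
We write $\E$ for an average over a finite set. For functions $f_i:V\to\mathbb C$, put
\[
\Lambda_X(f_1,\dots,f_m):=\E_{x\in V}\,\E_{R\in O(V)}\prod_{i=1}^m f_i(x+Rv_i).
\]
Then $\Lambda_X(E):=\Lambda_X(1_E,\dots,1_E)$ is the proportion of the congruent copies of $X$ that lie in $E$. Our first result solves Problem \ref{prob} for all $d\ge3$ over prime fields, and over their extensions of bounded degree.

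\begin{theorem}\label{main}
For $m\ge1$ and $\delta>0$ there is $c=c(m,\delta)>0$ with the following property. Let $d\ge3$, and let $q=p^n$ with $p\ge p_0(d,n,m,\delta)$. If $E\subseteq V$ and $|E|\ge\delta q^d$, then
\[
\Lambda_X(E)\ge c
\]
for every spherical configuration $X$ of $m$ points in $V$.
\end{theorem}

The configuration may span all of $V$, so for configurations of dimension at least three the ambient dimension is optimal. No non-degeneracy is assumed, and the affine relations in $X$ may have arbitrary coefficients. For instance, one may take $V=M_2(\F_p)$, $Q=\det$, and any $m$ matrices with the same determinant. The assumption that $X$ is spherical cannot be removed (Proposition \ref{nonsph}).

We deduce Theorem \ref{main} from the following counting theorem. A function is \emph{$1$-bounded} if its modulus is at most $1$.

\begin{theorem}\label{dil}
Let $d\ge3$ and $\varepsilon>0$, and let $q=p^n$ with $p\ge p_1(d,n,m,\varepsilon)$. For every spherical configuration $X$ of $m$ points, every $\lambda\in\F_q^*$, and all $1$-bounded $f_1,\dots,f_m$, we have
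\[
|\Lambda_{\lambda X}(f_1,\dots,f_m)-\Lambda_X(f_1,\dots,f_m)|\le\varepsilon.
\]
\end{theorem}

Theorem \ref{main} also applies to sets which, as in \cite{CKPV}, lie on a quadric. Give $V\oplus\F_q^2$ the form $Q(y)+ab$. Every non-degenerate quadratic space of dimension $d+2\ge5$ over $\F_q$ arises in this way.

\begin{corollary}\label{sph}
Let $d\ge3$, let $q=p^n$ with $p\ge p_2(d,n,m,\delta)$, and let
\[
S=\{(y,a,b)\in V\oplus\F_q^2:\ Q(y)+ab=r_0\},\qquad r_0\in\F_q.
\]
Every $E\subseteq S$ with $|E|\ge\delta|S|$ contains a congruent copy of every spherical configuration of $m$ points in $V$.
\end{corollary}

In view of \cite{LMP}, one might expect that it is enough for $q$, rather than $p$, to be large. Our last result shows that this is false.

\begin{theorem}\label{counter}
Let $q=p^n$ with $n\ge3$, and let $V=\F_q^d$, $d\ge2$, with the usual dot product. There are a configuration $X$ of twelve points on a circle of non-zero radius and a set $E\subseteq V$ with
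\[
|E|\ge p^{-2d-1}q^d
\]
such that $E$ contains no congruent copy of $X$.
\end{theorem}

Fixing $p$ and letting $n\to\infty$, we see that no dimension works in Problem \ref{prob} if all odd $q$ are allowed. The proof uses an identity for derivations. We recall this idea, and configurations made of three concentric squares, from recent work of P\'alv\"olgyi and of OpenAI on Euclidean non-Ramsey sets. We quote that work from memory and use no result from it. Our observation is that $\F_q$, which has no non-zero derivation, has a substitute on a subspace of bounded codimension.

We do not settle the case $d=2$ over prime fields, or the case in which $p$ and $n$ both tend to infinity. Our proof gives no explicit value of $p_0$.

\subsection{Outline of this paper}
Section \ref{pre} collects the tools. Section \ref{key} contains the key lemma, which says that the polynomial relations satisfied by the copies of $\lambda X$ do not depend on $\lambda\ne0$. Section \ref{control} bounds $\Lambda_X$ by a Gowers norm. In Section \ref{nil} we show that polynomial relations determine the averages of nilsequences. Theorems \ref{main} and \ref{dil} and Corollary \ref{sph} are proved in Section \ref{proofs}, and Theorem \ref{counter} in Section \ref{sharp}.

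\section{Preliminaries}\label{pre}

We assume $d\ge3$ until Section \ref{sharp}.

\subsection{Quadratic spaces}
A vector $e\ne0$ is isotropic if $Q(e)=0$. There are $\gg q^{d-1}$ such vectors, and $O(V)$ permutes them transitively by Witt's theorem. The form $Q$ does not vanish identically on a hyperplane, so it has at most $2q^{d-2}$ zeros there. Hence
\begin{equation}\label{iso}
\text{a proper subspace contains a proportion $O(1/q)$ of the isotropic vectors.}
\end{equation}
For isotropic $e$ and $w\in e^\perp$, the Eichler transformation
\begin{equation}\label{eich}
T_{e,w}(v)=v+(v\cdot e)w-(v\cdot w)e-\tfrac12Q(w)(v\cdot e)e
\end{equation}
belongs to $SO(V)$.

\begin{lemma}\label{param}
There is a polynomial map $t\mapsto R(t)$ from an affine space to $SO(V)$, defined over $\F_q$, whose image over $\overline{\F}_q$ is Zariski dense. Its degree and its number of variables are bounded in terms of $d$.
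\end{lemma}

\begin{proof}
Choose isotropic $e,e'\in V$ with $e\cdot e'=1$, and put $W=\{e,e'\}^\perp$. Working over $\overline{\F}_q$, let $U=\{T_{e,w}:w\in W\}$ and $U'=\{T_{e',w}:w\in W\}$. The closures $C_N$ of the sets $(UU')^N$ are irreducible and increasing, so $C_N=C_{N+1}$ for some $N\le d^2$. This $C_N$ is closed under multiplication, so it is an algebraic subgroup.

Write $a\wedge b$ for the map $v\mapsto(v\cdot a)b-(v\cdot b)a$. For $w,w'\in W$, the Lie algebra of $C_N$ contains $e\wedge w$, $e'\wedge w'$, and their bracket $w\wedge w'+(w\cdot w')\,e\wedge e'$. These elements span the Lie algebra of $SO(V)$. Thus $C_N=SO(V)$, and we take for $R(t)$ the product map onto $(UU')^N$.
\end{proof}

\subsection{Gowers norms}
For an additive subgroup $H\le V$, define
\[
\|f\|_{s,H}^{2^s}:=\E_{x\in V}\,\E_{h_1,\dots,h_s\in H}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(x+\omega_1h_1+\dots+\omega_sh_s),
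\]
where $\mathcal C$ is complex conjugation. These seminorms increase with $s$, and $\|f\|_{U^s}:=\|f\|_{s,V}$ is the usual Gowers norm. For $1$-bounded $g_i$ and $c_i\in\F_q^*$, the generalized von Neumann inequality gives
\begin{equation}\label{vN}
\Big|\E_{x\in V,\,t\in\F_q}f(x)\prod_{i=1}^sg_i(x+c_ite)\Big|\le\|f\|_{s,\F_qe}.
\end{equation}
We need the concatenation theorem of Tao and Ziegler in the case of subgroups.

\begin{theorem}[{\cite[Theorem 1.23]{TZ}}]\label{concat}
For $s\ge1$ and $\varepsilon>0$ there is $\varepsilon'=\varepsilon'(s,\varepsilon)>0$ such that, for every finite family of subgroups $(H_i)_{i\in I}$ and every $1$-bounded $f$,
\[
\E_{i,i'\in I}\|f\|_{2s-1,H_i+H_{i'}}\le\varepsilon'\quad\Longrightarrow\quad\E_{i\in I}\|f\|_{s,H_i}\le\varepsilon.
\]
\end{theorem}

\subsection{Nilsequences}
In a nilmanifold $G/\Gamma$, the group $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice. We write $\fg$ for the $\Q$-span of $\log\Gamma$, which is a Lie algebra over $\Q$. See \cite[Chapter 5]{CG} for the basic facts. A \emph{horizontal form} is a non-zero linear map $\fg\to\Q$ that vanishes on $[\fg,\fg]$.

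\begin{theorem}[Green, Tao and Ziegler \cite{GTZ}]\label{inv}
For $s\ge1$ and $\varepsilon>0$ there are $c,C>0$ and finitely many nilmanifolds, with fixed metrics, such that the following holds. If $f$ is $1$-bounded on an interval $I\subset\Z$ and $\|f\|_{U^{s+1}(I)}\ge\varepsilon$, then
\[
|\E_{k\in I}f(k)\overline{F(a^kb\Gamma)}|\ge c
\]
for one of these $G/\Gamma$, some $a,b\in G$, and some $1$-bounded $C$-Lipschitz function $F$.
\end{theorem}

\begin{theorem}[Green and Tao \cite{GT}]\label{equi}
Fix $G/\Gamma$, a continuous function $F$ on it, integers $l,k$, and $\varepsilon>0$. There is a finite set of horizontal forms with the following property. Let $\Xi:\Z^l\to\fg$ be a polynomial of degree at most $k$ such that $\exp(\Xi(w))\Gamma$ depends only on $w$ modulo a prime $p$. If
\[
\Big|\E_{w\in\F_p^l}F(\exp(\Xi(w))\Gamma)-\int_{G/\Gamma}F\Big|>\varepsilon,
\]
then, for some $\eta$ in this set, all non-constant coefficients of $\eta\circ\Xi$ are integers.
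\end{theorem}

This is the periodic case of \cite[Theorem 8.6]{GT}. Apply that theorem on $[N]^l$ to a Lipschitz approximation of $F$, with the filtration whose $i$th group is the $\lceil i/k\rceil$th term of the lower central series. Letting $N\to\infty$ through multiples of $p$ makes the non-constant coefficients in the binomial basis integers. Then multiply $\eta$ by $k!$.

Now fix primes $p=p_j\to\infty$ and a non-principal ultrafilter on the indices $j$. The symbol $\lim$ and the words ``almost all $j$'' refer to this ultrafilter. We usually suppress $j$.

\begin{definition}
Fix $D\ge1$. A \emph{periodic nilsequence} is a sequence of functions on $\F_p^D$ of the form
\begin{equation}\label{pn}
\psi(y)=F(\phi(y)),\qquad\phi(y)=\exp(Z(y)/p)\Gamma.
\end{equation}
Here $G/\Gamma$ and the continuous function $F$ are independent of $j$, and $Z=Z_j:\Z^D\to\fg$ is an additive map whose values commute and lie in $\log\Gamma$.
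\end{definition}

The conditions on $Z$ ensure that $\phi(y)$ depends only on $y$ modulo $p$. By taking products of nilmanifolds, we see that a continuous function of finitely many periodic nilsequences is again one. The next proof uses the periodization device of Manners \cite{Ma}.

\begin{lemma}\label{approx}
Let $f=f_j$ be $1$-bounded functions on $\F_p^D$. For every $s\ge1$ and $\varepsilon>0$ there is a $1$-bounded periodic nilsequence $\psi$ with $\lim\|f-\psi\|_{U^{s+1}}\le\varepsilon$.
\end{lemma}

\begin{proof}
We first claim that if $|g|\le2$ and $\lim\|g\|_{U^{s+1}}>\varepsilon$, then $|\lim\E\,g\overline{\psi'}|\ge c_0$ for some $1$-bounded periodic nilsequence $\psi'$, where $c_0=c_0(s,D,\varepsilon)>0$.

Represent $\F_p^D$ by the integer points of $[0,p)^D$, and cut $[0,1)^D$ into cubes of side $1/3$. For one cube $B$, the function $g(y)1_B(y/p)$ has norm at least $3^{-D}\varepsilon$ for almost all $j$. Put $\iota(y)=\sum_ay_ap^{a-1}$. On $pB\cap\Z^D$, the equation $y+y'=y''+y'''$ holds modulo $p$ if and only if it holds after applying $\iota$. We may therefore transfer the function to the interval $[0,p^D)$ and apply Theorem \ref{inv}. This gives
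\[
|\E_y\,g(y)\overline{\varphi(y/p)F(a^{\iota(y)}b\Gamma)}|\ge c_0
\]
for almost all $j$. Here $0\le\varphi\le1$ is a continuous approximation to $1_B$ supported in the interior of $B$. By finiteness and the Arzel\`a--Ascoli theorem, we have taken $G/\Gamma$ and $F$ independent of $j$.

Let $\mathcal P$ be the group of polynomial maps $\R^D\to G$ adapted to the lower central series, and let $\mathcal P_\Gamma$ be the lattice of those that map $\Z^D$ into $\Gamma$. Form the nilpotent group $\widetilde G=\mathcal P\rtimes\R^D$, where $\tau^uh\tau^{-u}=h(\cdot-u)$ for $u\in\R^D$. It has the lattice $\widetilde\Gamma=\mathcal P_\Gamma\rtimes\Z^D$. The function
\[
\widetilde F(h\tau^u\widetilde\Gamma):=\sum_{k\in\Z^D}\varphi(u+k)F(h(u+k)\Gamma)
\]
is well defined, continuous and $1$-bounded. For $h(u)=a^{p\iota(u)}b$ we have
\[
\widetilde F(h\tau^{y/p}\widetilde\Gamma)=\varphi(y/p)F(a^{\iota(y)}b\Gamma).
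\]
Write $h=h_0\gamma$, with $h_0$ in a fixed compact set and $\gamma\in\widetilde\Gamma$. Then $h\tau^{y/p}\widetilde\Gamma=h_0\exp(Z(y)/p)\widetilde\Gamma$, where $Z(y)=\log(\gamma\tau^y\gamma^{-1})$. Replacing $h_0$ by its limit and absorbing it into $\widetilde F$ proves the claim.

Choose a periodic nilsequence $\psi$ for which $\lim\E|f-\psi|^2$ is within $c_0^2/2$ of its infimum. Composing with the nearest-point map onto the unit disc, we may assume that $\psi$ is $1$-bounded. If the lemma fails for $\psi$, apply the claim to $g=f-\psi$ and put $z=\lim\E\,g\overline{\psi'}$. Passing to $\psi+z\psi'$ lowers $\lim\E|f-\psi|^2$ by at least $c_0^2$, a contradiction.
\end{proof}

\section{The key lemma}\label{key}

On the sphere $Q(v)=r$ we have
\begin{equation}\label{polar}
Q(x+\lambda Rv)=Q(x)+\lambda^2r+2\lambda\,x\cdot Rv.
\end{equation}
This is the identity used in \cite{CKPV}. The term $\lambda^2r$ is the same at every point of the sphere, so comparing the values of $Q$ at different points does not reveal it. The following lemma extends this observation to all polynomials, using Darboux's differential equation for spherical means.

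\begin{lemma}\label{keylem}
Let $\Bbbk$ be an algebraically closed field of characteristic $p>2s+d$, and let $Q$ be a non-degenerate quadratic form on $\Bbbk^d$. Suppose that $Q(v_i)=r$ for $1\le i\le m$, and let $P_1,\dots,P_m$ be polynomials of degree at most $s$. Put
\[
u(x,\lambda,R)=\sum_{i=1}^mP_i(x+\lambda Rv_i),\qquad x\in\Bbbk^d,\ \lambda\in\Bbbk,\ R\in SO(Q).
\]
If $u(\cdot,\lambda_0,\cdot)=0$ for some $\lambda_0\ne0$, then $u=0$.
\end{lemma}

\begin{proof}
Choose coordinates in which $Q(y)=\sum y_a^2$. Let $\Delta=\sum\partial_a^2$, $\mathcal E=\sum y_a\partial_a$ and $J_{ab}=y_a\partial_b-y_b\partial_a$. The formula for the Laplacian in polar coordinates,
\[
\mathcal E(\mathcal E+d-2)+\sum_{a<b}J_{ab}^2=Q(y)\Delta,
\]
is an identity over $\Z$, so it holds over $\Bbbk$. Apply it to $y\mapsto P_i(x+y)$ and evaluate at $y=\lambda Rv_i$.

Under this substitution $\mathcal E$ becomes $\vartheta=\lambda\partial_\lambda$, and $\Delta$ becomes $\Delta_x$. The operator $J_{ab}$ becomes differentiation in $R$ along left multiplication by an infinitesimal rotation. Hence $\sum J_{ab}^2$ becomes an operator $\Omega$ on the regular functions on $SO(Q)$, which does not depend on $i$, $x$ or $\lambda$. Finally, $Q(y)$ becomes $\lambda^2r$ \emph{for every $i$}. Summing over $i$, we obtain
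\begin{equation}\label{darboux}
\big(\vartheta(\vartheta+d-2)+\Omega\big)u=\lambda^2r\,\Delta_xu.
\end{equation}

Suppose that $u\ne0$, and write its homogeneous part of highest degree in $x$ as $\sum_{\nu=0}^s\lambda^\nu u_\nu(x,R)$. The right side of \eqref{darboux} has lower degree in $x$, so
\[
\Omega u_\nu=-\nu(\nu+d-2)u_\nu.
\]
These eigenvalues are distinct because $p>2s+d$. By hypothesis $\sum_\nu\lambda_0^\nu u_\nu=0$. Hence every $u_\nu$ vanishes, a contradiction.
\end{proof}

\begin{definition}
Let $\pi=(\pi_1,\dots,\pi_m):\F_p^l\to(\F_p^D)^m$ be a polynomial map. We denote by $\Rel_s(\pi)$ the set of tuples $(P_1,\dots,P_m)$ of polynomials over $\F_p$ of degree at most $s$ for which $\sum_iP_i\circ\pi_i$ is the zero polynomial.
\end{definition}

Let $R(t)$ be the map from Lemma \ref{param}. For a configuration $X$ and $\lambda\in\F_q$, define
\[
\pi^\lambda(x,t)=\big(x+\lambda R(t)v_1,\dots,x+\lambda R(t)v_m\big).
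\]
After choosing bases over $\F_p$, we regard $\pi^\lambda$ as a polynomial map over $\F_p$, with $D=nd$.

\begin{proposition}\label{rel}
Suppose that $Q(v_1)=\dots=Q(v_m)$ and $p>2s+d$. Then $\Rel_s(\pi^\lambda)$ is the same for all $\lambda\in\F_q^*$, and each of its elements satisfies $\sum_iP_i(0)=0$.
\end{proposition}

\begin{proof}
It suffices to show that $\Rel_s(\pi^\lambda)\subseteq\Rel_s(\pi^\mu)$ for $\lambda\ne0$ and every $\mu\in\F_q$. The last assertion then follows by taking $\mu=0$ and $x=0$.

Let $\Bbbk=\overline{\F}_p$. The $n$ embeddings $\sigma:\F_q\to\Bbbk$ identify $\F_q\otimes_{\F_p}\Bbbk$ with $\Bbbk^n$. Over $\Bbbk$, the map $\pi^\lambda$ is therefore the product of the maps
\[
(x_\sigma,t_\sigma)\mapsto\big(x_\sigma+\lambda^\sigma R^\sigma(t_\sigma)v_i^\sigma\big)_{i\le m}
\]
in independent variables. Take a relation, and give arbitrary values to the variables of all factors but one. Since $R^\sigma$ has dense image, Lemma \ref{keylem} applies to the remaining factor. It allows us to replace $\lambda^\sigma$ by $\mu^\sigma$ there. We do this for each $\sigma$ in turn.
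\end{proof}

\section{Control by a Gowers norm}\label{control}

In this section $X$ need not be spherical. We begin with a case of Bergelson's PET induction \cite{Be}, arranged so that the bounds do not depend on the coefficients.

\begin{lemma}\label{pet}
For each $m$ there is $M$ with the following property. Let $e\in V\setminus\{0\}$, let $a_1,\dots,a_m\in\F_q$ be distinct, and let $b_1,\dots,b_m\in V$. For $1$-bounded $f_i$, the average
\[
\Theta=\E_{x\in V,\,t\in\F_q}\prod_if_i(x+a_it^2e+tb_i)
\]
satisfies $|\Theta|^M\le\|f_1\|_{M,\F_qe}+O_m(1/q)$.
\end{lemma}

\begin{proof}
We allow the $a_i$ to repeat, and we group the indices into classes according to the value of $a_i$. Call $\Theta$ admissible if $b_i-b_1\in\F_q^*e$ for every $i\ne1$ in the class of $1$. The given average is admissible.

Suppose that $\Theta$ is admissible and that $k$ is an index outside the class of $1$. After translating $x$, we may assume $a_k=0$ and $b_k=0$, so that $a_1\ne0$. The Cauchy--Schwarz inequality in $x$ removes $f_k$ and gives $|\Theta|^2\le\E_{h\in\F_q}\Theta_h$, where
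\[
\Theta_h=\E_{x,t}\prod_{i\ne k}f_i(x+a_it^2e+tb_i)\,f_{i,h}\big(x+a_it^2e+t(b_i+2a_ihe)\big)
\]
and $f_{i,h}$ is a translate of $\overline{f_i}$. When $a_i=0$, the two factors merge into one. Thus the class of $k$ loses one member, the other classes double, and no new class appears. Since $a_1\ne0$, each index in the class of $1$ destroys admissibility for at most one $h$. So $|\Theta|^2\le|\Theta_h|+O(1/q)$ for some admissible $\Theta_h$ with the same first function $f_1$.

We repeat this step until the chosen class is empty, and then pass to the next class. After $O_m(1)$ steps only the class of $1$ remains. After one more translation of $x$, inequality \eqref{vN} applies.
\end{proof}

\begin{proposition}\label{gow}
There is $s=s(d,m)$ such that for every $\varepsilon>0$ there is $\varepsilon'=\varepsilon'(d,m,\varepsilon)>0$ with the following property. If $q\ge1/\varepsilon'$, the $f_i$ are $1$-bounded, and $\min_i\|f_i\|_{U^{s+1}}\le\varepsilon'$, then $|\Lambda_X(f_1,\dots,f_m)|\le\varepsilon$ for every configuration $X$ of $m$ points.
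\end{proposition}

\begin{proof}
We may assume that the minimum is attained at $i=1$. By \eqref{iso}, there is an isotropic $e$ for which the numbers $v_i\cdot e$ are distinct. Since $d\ge3$, there is $w\in e^\perp$ with $Q(w)\ne0$. In the definition of $\Lambda_X$, replace $R$ by $RT_{e,tw}$ and average over $t\in\F_q$. By \eqref{eich}, the coefficients of $t^2$ in the vectors $RT_{e,tw}v_i$ are distinct multiples of $Re$. Absorbing the constant terms into the $f_i$, we obtain from Lemma \ref{pet} that
\[
|\Lambda_X(f_1,\dots,f_m)|^M\le\E_R\|f_1\|_{M,\F_qRe}+O_m(1/q).
\]
Apply Theorem \ref{concat} $d$ times. The average on the right is as small as we wish, provided that $\E_H\|f_1\|_{s+1,H}$ is small enough. Here $s=s(d,m)$, and $H$ is the span of $2^d$ independent random isotropic vectors. By \eqref{iso}, we have $H=V$ with probability $1-O_d(1/q)$, and the proposition follows.
\end{proof}

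\section{Nilsequences on polynomial families}\label{nil}

For patterns with fixed integer coefficients, the role of polynomial relations was studied by Gowers and Wolf \cite{GW} and by Kuca \cite{Ku}. Our coefficients vary with $p$, and lifting them to $\Z$ creates carries which a nilsequence can detect. We remove the carries by passing to a power series ring, in the spirit of the Ax--Kochen principle.

Let $\mathcal Z$ be the ultrapower of $\Z$, and let $\varpi=(p_j)\in\mathcal Z$. The field $K=\mathcal Z/\varpi\mathcal Z$ is the ultraproduct of the fields $\F_{p_j}$, and it has characteristic zero.

\begin{lemma}\label{cohen}
There is a surjective ring homomorphism $\rho:\mathcal Z[1/\varpi]\to K((\varpi))$ such that $\rho(\varpi)=\varpi$ and $\rho^{-1}(K[[\varpi]])=\mathcal Z$. For $z\in\mathcal Z$, the constant term of $\rho(z)$ is $z\bmod\varpi$.
\end{lemma}

\begin{proof}
The ring $\widehat{\mathcal Z}=\varprojlim\mathcal Z/\varpi^k\mathcal Z$ is a complete discrete valuation ring with uniformizer $\varpi$ and residue field $K$. As $K$ has characteristic zero, this ring is isomorphic to $K[[\varpi]]$, compatibly with the residue maps \cite[Chapter II, \S4]{Se}.

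The natural map $\mathcal Z\to\widehat{\mathcal Z}$ is onto. Indeed, a series $\sum_ka_k\varpi^k$ with $a_k=(a_{k,j})_j\in\mathcal Z$ is the image of $(\sum_{k\le j}a_{k,j}p_j^k)_j$. The preimage of $\varpi^k\widehat{\mathcal Z}$ is $\varpi^k\mathcal Z$. Inverting $\varpi$ gives $\rho$.
\end{proof}

Write $L=K((\varpi))=L_-\oplus L_+$, where $L_-=\varpi^{-1}K[\varpi^{-1}]$ and $L_+=K[[\varpi]]$. Both summands are vector spaces over $K$.

\begin{proposition}\label{compare}
Fix $l,D,m$, and let $\pi,\pi':\F_p^l\to(\F_p^D)^m$ be sequences of polynomial maps of bounded degree. Suppose that for each $s$, and for almost all $j$, we have $\Rel_s(\pi)=\Rel_s(\pi')$, and every element of this set satisfies $\sum_iP_i(0)=0$. Then, for all periodic nilsequences $\psi_1,\dots,\psi_m$,
\[
\lim\E_{w\in\F_p^l}\prod_i\psi_i(\pi_i(w))=\lim\E_{w\in\F_p^l}\prod_i\psi_i(\pi_i'(w)).
\]
\end{proposition}

\begin{proof}
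Taking a product of nilmanifolds, we may assume that $\psi_i=F_i\circ\phi$ with a single $\phi$ as in \eqref{pn}. We will show that both sides equal the integral of $F_1\otimes\dots\otimes F_m$ over the same subnilmanifold of $(G/\Gamma)^m$.

\smallskip
\noindent\textbf{Step 1: integer coordinates.}
Choose an additive lattice $\fl\subset\fg$ and an integer $N$ with $\fl\subseteq\log\Gamma\subseteq N^{-1}\fl$. After replacing $\fl$ and $N$ by multiples, we may assume that the product $A*B=\log(\exp A\exp B)$ is given in a basis of $\fl$ by polynomials with integer coefficients. Then $*$ is a group law on $\fl\otimes\mathcal R$ for every commutative ring $\mathcal R$, and it commutes with ring homomorphisms.

Multiplying $Z$ by an integer that is divisible by $N$ and congruent to $1$ modulo $p$ does not change $\phi$. So we may assume that $Z$ takes values in $\fl$. The sequence $(Z_j)$ is then a linear polynomial $Z(y)\in\fl\otimes\mathcal Z[y]$.

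\smallskip
\noindent\textbf{Step 2: a factorization.}
We claim that
\begin{equation}\label{birk}
\rho(Z(y)/\varpi)=\xi(y)*\kappa(y),\qquad\xi\in\fg\otimes L_-[y],\quad\kappa\in\fg\otimes L_+[y],
\end{equation}
with $\xi(0)=\kappa(0)=0$. Here $\rho$ acts on coefficients.

Let $\fg=\fg_1\supseteq\fg_2\supseteq\cdots$ be the lower central series, and start from $\xi=\kappa=0$. Suppose that the left side of \eqref{birk} minus the right side lies in $\fg_k\otimes L[y]$. Split this difference according to $L=L_-\oplus L_+$, and add the two parts to $\xi$ and $\kappa$. The new difference lies in $\fg_{k+1}\otimes L[y]$, and no constant term in $y$ appears. The claim follows by induction.

\smallskip
\noindent\textbf{Step 3: the subalgebra.}
Since $\pi$ and $\pi'$ have bounded degree, they define polynomial maps over $K\subset L$. Put
\[
\Xi=(\xi\circ\pi_i)_{i\le m},\qquad\Xi'=(\xi\circ\pi_i')_{i\le m}.
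\]
Both lie in $\fg^m\otimes L_-[w]$. Given a linear map $\eta=(\eta_1,\dots,\eta_m):\fg^m\to\Q$, write $\eta_i(\xi)$ as a finite sum $\sum_{k\ge1}\varpi^{-k}P_{i,k}$, with $P_{i,k}\in K[y]$ and $P_{i,k}(0)=0$. Then
\[
\eta(\Xi)=\sum_{k\ge1}\varpi^{-k}\sum_iP_{i,k}\circ\pi_i,
\]
and likewise for $\Xi'$. The hypotheses pass to polynomials over the ultraproduct $K$. They give:
\begin{enumerate}
\item[(a)] $\eta(\Xi)=0$ if and only if $\eta(\Xi')=0$;
\item[(b)] if $\eta(\Xi)$ or $\eta(\Xi')$ is constant in $w$, then it is zero.
\end{enumerate}
For (b), suppose that $\sum_iP_{i,k}\circ\pi_i=c$. Then $(P_{1,k}-c,P_{2,k},\dots,P_{m,k})$ is a relation, and so $c=\sum_iP_{i,k}(0)=0$.

Let $\fh$ be the smallest Lie subalgebra of $\fg^m$ over $\Q$ with $\Xi\in\fh\otimes L[w]$. By (a), we obtain the same subalgebra from $\Xi'$. Put $H=\exp(\fh\otimes\R)$, and let $Y=H/(H\cap\Gamma^m)\subseteq(G/\Gamma)^m$. By symmetry, it remains to prove that
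\begin{equation}\label{goal}
\lim\E_w\prod_iF_i(\phi(\pi_i(w)))=\int_YF_1\otimes\dots\otimes F_m.
\end{equation}

\smallskip
\noindent\textbf{Step 4: the orbit lies in $Y$.}
By Lemma \ref{cohen}, we can choose
\[
\widetilde\pi_i\in\mathcal Z[w]^D,\qquad\widetilde\Xi\in(\fh\cap\fl^m)\otimes\mathcal Z[1/\varpi][w]
\]
with $\rho(\widetilde\pi_i)=\pi_i$ and $\rho(\widetilde\Xi)=\Xi$. For almost all $j$, the $j$th component of $\widetilde\pi_i$ is an integer polynomial that reduces to the given map $\pi_i$ modulo $p$. By \eqref{birk}, the image under $\rho$ of
\[
(-\widetilde\Xi)*\big(Z(\widetilde\pi_i)/\varpi\big)_{i\le m}
\]
is $(\kappa\circ\pi_i)_{i\le m}$, which has coefficients in $L_+$. Hence the displayed polynomial belongs to $\fl^m\otimes\mathcal Z[w]$. Since $\exp\fl\subseteq\Gamma$, for almost all $j$ we have
\begin{equation}\label{orbit}
\big(\phi(\pi_i(w))\big)_{i\le m}=\exp(\widetilde\Xi_j(w))\Gamma^m\qquad\text{for all }w\in\Z^l.
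\end{equation}
The polynomials $\widetilde\Xi_j$ take values in $\fh$ and have bounded degree. By \eqref{orbit}, their orbits in $Y$ are periodic modulo $p$.

\smallskip
\noindent\textbf{Step 5: equidistribution.}
Suppose that \eqref{goal} fails. By Theorem \ref{equi} for $Y$, there is one horizontal form $\eta$ on $\fh$ such that $\eta(\widetilde\Xi_j)$ has integer non-constant coefficients for almost all $j$. Passing to a multiple, we may assume that $\eta$ is integral on $\fh\cap\fl^m$.

Applying $\rho$, we see that the non-constant coefficients of $\eta(\Xi)$ lie in $L_+$. They also lie in $L_-$, so they vanish. Extend $\eta$ linearly to $\fg^m$. By (b) we have $\eta(\Xi)=0$. But the kernel of $\eta$ in $\fh$ is a proper Lie subalgebra, which contradicts the minimality of $\fh$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{dil}}\label{proofs}

\subsection{Proof of Theorem \ref{dil}}
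Suppose that the theorem fails for some $d,n,m,\varepsilon$. Then there are primes $p=p_j\to\infty$, together with spaces $V$, configurations $X$, scalars $\lambda$ and functions $f_i$ depending on $j$, for which the difference exceeds $\varepsilon$. Translating $X$ changes neither $\Lambda_X$ nor $\Lambda_{\lambda X}$, so we may assume that $Q$ is constant on $X$. Identify $V$ with $\F_p^{nd}$.

Take $s$ from Proposition \ref{gow}. By Lemma \ref{approx}, there are $1$-bounded periodic nilsequences $\psi_i$ with $\lim\|f_i-\psi_i\|_{U^{s+1}}$ as small as we please. Replace the $f_i$ by the $\psi_i$ one at a time, applying Proposition \ref{gow} to $(f_i-\psi_i)/2$ for both $X$ and $\lambda X$. We obtain
\[
|\Lambda_{\lambda X}(\psi_1,\dots,\psi_m)-\Lambda_X(\psi_1,\dots,\psi_m)|>\varepsilon/2
\]
for almost all $j$. If $R_0$ is uniform in $O(V)$, then so is $R(t)R_0$ for each $t$. Hence there is $R_0$, depending on $j$, such that
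\[
\Big|\E_{x,t}\prod_i\psi_i(x+\lambda R(t)R_0v_i)-\E_{x,t}\prod_i\psi_i(x+R(t)R_0v_i)\Big|>\varepsilon/2.
\]
These are the averages over the maps $\pi^\lambda$ and $\pi^1$ attached to $R_0X$. By Proposition \ref{rel}, the two maps satisfy the hypotheses of Proposition \ref{compare}. So the averages have the same limit, a contradiction. \qed

\subsection{Proof of Theorem \ref{main}}
By the multidimensional Szemer\'edi theorem \cite{FK}, there is $N=N(m,\delta)$ such that every subset of $[N]^m$ of density at least $\delta/2$ contains points $z,z+k\mathbf e_1,\dots,z+k\mathbf e_m$ with $k\ge1$. Here the $\mathbf e_i$ are the standard basis vectors. Assume that $p>N$.

Choose $x\in V$, $R\in O(V)$ and $\lambda\in\F_q^*$ uniformly at random. The set
\[
\Big\{z\in[N]^m:\ x+\lambda\sum_iz_iRv_i\in E\Big\}
\]
has expected density at least $\delta$. So with probability at least $\delta/2$ it has density at least $\delta/2$, and then it contains such a pattern. There are at most $N^{m+1}$ choices of $(z,k)$. For each of them, the triple $(x+\lambda\sum_iz_iRv_i,\,R,\,k\lambda)$ is again uniform. Therefore
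\[
\E_{\lambda\in\F_q^*}\Lambda_{\lambda X}(E)\ge\frac{\delta}{2N^{m+1}}=:2c.
\]
Theorem \ref{dil} with $\varepsilon=c$ gives $\Lambda_X(E)\ge c$. \qed

\subsection{Proof of Corollary \ref{sph}}
We may assume that $Q(v_i)=r$ for all $i$. At most $2q^d$ points of $S$ have $a=0$. For each $a\ne0$, the corresponding slice of $S$ is parametrized by
\[
y\mapsto\big(y,\,a,\,(r_0-Q(y))/a\big),\qquad y\in V.
\]
For large $q$, the set $E$ has density at least $\delta/2$ in one of these slices. By Theorem \ref{main}, it contains the points with parameters $x+Rv_1,\dots,x+Rv_m$ for some $x$ and $R$. By \eqref{polar}, these points are the images of the $v_i$ under an affine map with linear part
\[
v\mapsto\big(Rv,\,0,\,-2(x\cdot Rv)/a\big).
\]
This linear map is injective and preserves the quadratic form. By Witt's theorem it extends to an isometry of $V\oplus\F_q^2$. \qed

\section{Sharpness of Theorem \ref{main}}\label{sharp}

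We first recall why $X$ must be spherical. The argument is that of \cite{EG}; see also \cite{LMP}.

\begin{proposition}\label{nonsph}
If a configuration $X$ of $m$ points is not spherical, then some $E\subseteq V$ with $|E|\ge(4m)^{-m}q^d$ contains no congruent copy of $X$.
\end{proposition}

\begin{proof}
Since $X$ is not spherical, $Q$ does not agree on $X$ with an affine function. Hence there are $c_i\in\F_q$ with
\[
\sum c_i=0,\qquad\sum c_iv_i=0,\qquad\sum c_iQ(v_i)=\frac{p-1}2.
\]
Every congruent copy $(y_i)$ satisfies the same equations. Let $\ell:\F_q\to\F_p$ be $\F_p$-linear with $\ell(1)=1$. Cut $(\R/\Z)^m$ into cubes of side $1/(4m)$, and let $E$ be the largest preimage of a cube under $y\mapsto(\ell(c_iQ(y))/p)_{i\le m}$.

If a copy $(y_i)$ lies in $E$, then $\sum_i\ell(c_iQ(y_i))/p$ is within $1/4$ of $\sum_i\ell(c_iQ(y_1))/p=0$ in $\R/\Z$. This is impossible, because it equals $(p-1)/(2p)$.
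\end{proof}

\subsection{Proof of Theorem \ref{counter}}
Write $\F_q=\F_p(\theta)$. Every element is a unique polynomial in $\theta$ of degree less than $n$. Let $z\mapsto z'$ denote formal differentiation of this polynomial, applied to vectors coordinatewise. This map is $\F_p$-linear, and
\begin{equation}\label{leib}
(\alpha z)'=\alpha'z+\alpha z'\qquad\text{whenever }\deg\alpha\le2\text{ and }\deg z\le n-3.
\end{equation}

Put $a=1-\theta^2$, $b=2\theta$ and $c=1+\theta^2$. Then
\begin{equation}\label{pyth}
a^2+b^2-c^2=0,\qquad aa'+bb'-cc'=0,\qquad(a')^2+(b')^2-(c')^2=4.
\end{equation}
Let $X$ consist of the twelve distinct points
\[
(\pm a,\pm b),\quad(\pm b,\pm a),\quad(\pm c,0),\quad(0,\pm c)
\]
in the plane of the first two coordinates. They lie on the circle $Q=c^2\ne0$. Give the first eight points the weight $\mu(v)=1$, and the last four the weight $\mu(v)=-2$.

For $v=(\alpha,\beta)\in X$, consider the five quantities $1,\alpha,\beta,\alpha',\beta'$. By the sign symmetries and \eqref{pyth}, the $\mu$-weighted sum over $X$ of any product of two of them, squares included, is zero, with the two exceptions
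\begin{equation}\label{mom}
\sum_{v\in X}\mu(v)(\alpha')^2=\sum_{v\in X}\mu(v)(\beta')^2=16.
\end{equation}

Let $V_0$ be the $\F_p$-subspace of vectors whose coordinates have degree at most $n-3$. Then $|V_0|=p^{-2d}q^d$. Let $\ell:\F_q\to\F_p$ be $\F_p$-linear with $\ell(1)=1$, and let $E$ be a largest level set of $y\mapsto\ell(Q(y'))$ in $V_0$. We have $|E|\ge p^{-2d-1}q^d$.

Suppose that $E$ contains a congruent copy of $X$. Its points have the form
\[
y_{(\alpha,\beta)}=x+\alpha u+\beta w,\qquad Q(u)=Q(w)=1.
\]
Since $a+c=2$, we have
\[
2x=y_{(c,0)}+y_{(-c,0)},\qquad4u=y_{(c,0)}-y_{(-c,0)}+y_{(a,b)}-y_{(-a,b)},
\]
and there is a similar formula for $4w$. Hence $x,u,w\in V_0$, and \eqref{leib} gives
\[
y_{(\alpha,\beta)}'=x'+\alpha u'+\beta w'+\alpha'u+\beta'w.
\]
Expanding $Q$ and using \eqref{mom}, we find
\[
\sum_{v\in X}\mu(v)Q(y_v')=16Q(u)+16Q(w)=32.
\]
Now apply $\ell$. The left side gives $0$, because $\ell(Q(y'))$ is constant on $E$ and $\sum_v\mu(v)=0$. The right side gives $32$, which is non-zero in $\F_p$. This contradiction proves the theorem. \qed

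\end{document}
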